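\documentclass[11pt,reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[T1]{fontenc}
\usepackage[colorlinks=true]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem*{thm*}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{cor*}{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\theoremstyle{definition}
\newtheorem{defin}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\A}{\mathbb A}
\newcommand{\T}{\mathbb T}
\newcommand{\II}{\mathbb I}
\newcommand{\JJ}{\mathbb J}
\newcommand{\cO}{\mathcal O}
\newcommand{\cG}{\mathcal G}
\newcommand{\sF}{\mathscr F}
\newcommand{\fp}{\mathfrak p}
\newcommand{\Qpb}{\overline{\Q}_p}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
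\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\tr}{tr}

\title{Selmer Groups in Towers of Hilbert Modular Varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the cohomology with constant coefficients of $p$-adic towers of Hilbert modular varieties. We prove the weak Leopoldt conjecture for almost all of the Asai representations that occur in it. For almost all of the ordinary non-CM ones, we show that the Bloch--Kato Selmer groups have the conjectured dimension at the two near-central twists and at all but finitely many cyclotomic twists. The totally real field must satisfy a condition which holds, for example, when it is Galois of even degree or when its degree is a power of two. Nothing is assumed about residual representations. The proof uses no Euler system: we apply potential automorphy and Thorne's theorem on adjoint Selmer groups in one auxiliary weight, and use a control theorem to transfer the result to weight two.
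\end{abstract}
\maketitle

\section{Introduction}

Fix an odd prime $p$ and put $\Gamma=\Gal(\Q(\mu_{p^\infty})/\Q)$. The Tate modules of the Jacobians in a $p$-adic tower of modular curves are sums of two-dimensional representations $\rho_f$, indexed by the weight two newforms $f$ in the tower. A basic problem is to compute their Galois cohomology. Recall that a $p$-adic representation of $G_\Q$ with lattice $T$, unramified outside a finite set $\Sigma$ containing $p$, satisfies the \emph{weak Leopoldt conjecture} \cite{PR95} if
$$
\varprojlim_n H^2(G_{\Q(\mu_{p^n}),\Sigma},T)
$$
is a torsion $\Z_p[[\Gamma]]$-module. We write $H^1_f$ for Bloch--Kato Selmer groups, and $\psi$ will always denote a character of $\Gamma$ of finite order. For modular curves one has the following result \cite[Theorems 12.4, 13.5 and 14.2]{Kat04}.

\begin{thm}[Kato]\label{kato}
Let $f$ be a newform of weight two.

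\noindent (a) The weak Leopoldt conjecture holds for $\rho_f$.

\noindent (b) We have $H^1_f(\Q,\rho_f\otimes\psi)=0$ for all but finitely many $\psi$.
\end{thm}

The proof needs an Euler system and a non-vanishing theorem for $L$-values. For a Hilbert modular variety of dimension $g$, the place of $\rho_f$ is taken by Asai representations of dimension $2^g$. When $g=2$ there is an Euler system \cite{LLZ18}, and Sheth \cite{She24} proved a control theorem for Hilbert modular varieties in order to make it vary in Hida families. The control theorem holds in every dimension, but for $g\geq4$ no Euler system is known, and in general the Asai $L$-function is not known to have a meromorphic continuation. With constant coefficients the Hodge numbers are the binomial coefficients $\binom gi$, so potential automorphy theorems for regular weights do not apply either.

The purpose of this paper is to prove an analogue of Theorem \ref{kato} for almost all of these representations, in arbitrarily large even dimension.

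\subsection{Main results.}\label{main}
Let $F$ be a totally real field of degree $g=2m$ in which $p$ is unramified, and let $\widetilde F$ be its Galois closure. Our hypothesis on $F$ is the following.
\begin{itemize}
\item[(H)] Some element of $\Gal(\widetilde F/\Q)$ permutes the embeddings of $F$ in cycles which all have even length.
\end{itemize}
This holds if $F/\Q$ is Galois, if $g$ is a power of $2$, or if $\Gal(\widetilde F/\Q)=S_g$ (see Remark \ref{remH}).

Let $G=\Res_{F/\Q}\PGL_2$ and fix a neat open compact subgroup $U^{(p)}\subseteq G(\A_f^{(p)})$. We consider two towers of Hilbert modular varieties $Y(U_n)$, with $U_n=U^{(p)}U_{n,p}$ and $n\geq1$. To each we attach an integer $d$, a set of twists $\mathcal J$, and multiplicities $\mu_n(\pi)$ for the cuspidal representations $\pi$ of $G(\A)$.
\begin{itemize}
\item In the \emph{ordinary tower}, $U_{n,p}$ consists of the elements of $G(\Z_p)$ which are upper triangular and unipotent modulo $p^n$. Writing $e_{\ord}$ for Hida's projector, we put
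$$
d=g,\qquad \mathcal J=\Z,\qquad \mu_n(\pi)=\dim e_{\ord}\,\pi_f^{U_n}.
$$
\item In the \emph{full tower}, $U_{n,p}$ is the principal congruence subgroup of level $p^n$. We put
$$
d=3g,\qquad \mathcal J=\{j\in\Z: j\leq-m\text{ or }j>m\},\qquad \mu_n(\pi)=\dim\pi_f^{U_n}.
$$
\end{itemize}
We say that a property holds for \emph{almost all $\pi$} if the sum of $\mu_n(\pi)$, over the non-CM forms $\pi$ of parallel weight two for which it fails, is $O(p^{(d-1)n})$. The sum over all non-CM forms of parallel weight two has exact order $p^{dn}$, unless the tower contains no such form (Proposition \ref{size}).

Let $V_\pi$ be the Asai representation of $\pi$, twisted so that it is self-dual of weight $0$. In parallel weight two it is the contribution of $\pi$ to $H^g_{\text{\'et}}(Y(U_n)_{\overline\Q},\Qpb(m))$. Put
$$
s(j)=\max\Bigl\{0,\ \sum_{i>m-j}\binom gi-2^{g-1}\Bigr\}.
$$
Thus $s(j)=0$ for $j\leq0$, while $s(1)=\frac12\binom gm$ and $s(j)=2^{g-1}$ for $j>m$. If $V_\pi$ contains no Tate classes, then the Bloch--Kato conjecture and the expected analytic properties of the Asai $L$-function predict that
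\begin{equation}\label{BK}
\dim H^1_f(\Q,V_\pi(j)\otimes\psi)=s(j).
\end{equation}
For $j<0$ the relevant $L$-value is an absolutely convergent Euler product, so no analytic hypothesis enters the prediction.

\begin{thm*}[Theorem \ref{mainthm}]
Assume \textup{(H)}. The following hold in each of the two towers.

\noindent (a) For almost all $\pi$, the weak Leopoldt conjecture holds for $V_\pi$.

\noindent (b) For almost all $\pi$, the equality \eqref{BK} holds for all but finitely many pairs $(j,\psi)$ with $j\in\mathcal J$.

\noindent (c) There is a finite set $\mathcal E$ of pairs $(j,\psi)$, none of which has $j\in\{0,1\}$, such that for each $(j,\psi)\notin\mathcal E$ with $j\in\mathcal J$, the equality \eqref{BK} holds for almost all $\pi$.
\end{thm*}

In particular, for almost all $\pi$ in the ordinary tower,
$$
H^1_f(\Q,V_\pi)=0\qquad\text{and}\qquad\dim H^1_f(\Q,V_\pi(1))=\frac12\binom gm .
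$$
The prime $p$ need not split in $F$, and residual representations may be reducible.

The proof has three steps. First, the proportion of forms lying in a constructible subset of the spectrum of the big Hecke algebra does not depend on the weight. Second, in a sufficiently non-parallel weight, (H) lets us realize $V_\pi$, over a finite extension of $\Q$, inside the adjoint of an irreducible automorphic representation of dimension $2^{m+1}$. Its Selmer group then vanishes by a theorem of Thorne. Third, we find a Zariski open condition which follows from this vanishing and which implies \eqref{BK} in weight two.

The theorem falls short of the full conjectures in several ways. It does not decide the case of any given $\pi$ of weight two, and we do not prove that $\mathcal E$ is empty. For non-ordinary forms it omits the twists $-m<j\leq m$. It says nothing about fields of odd degree.

\subsection{Arithmetic applications.}
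The theorem determines the growth of the Selmer groups of the cohomology groups studied in \cite{She24}, in the case of trivial central character. Let $\mathfrak m$ be a maximal ideal of the spherical Hecke algebra whose residual representation has non-solvable image, and put $H_n=e_{\ord}H^g_{\text{\'et}}(Y(U_n)_{\overline\Q},\Z_p)_{\mathfrak m}\otimes\Q_p$.

\begin{cor*}[Corollary \ref{lastcor}]
Assume \textup{(H)}. In the ordinary tower we have $\dim H^1_f(\Q,H_n(m))=O(p^{(g-1)n})$ and
$$
\dim H^1_f(\Q,H_n(m+1))=2^{-g-1}\binom gm\dim H_n+O(p^{(g-1)n}).
$$
\end{cor*}

\subsection{Comparison with other work.}
For $g=2$, Grossi--Loeffler--Zerbes \cite{GLZ24} prove that the Selmer groups of the critical twists of $V_\pi$ vanish, using the Euler system of \cite{LLZ18} and its variation in families \cite{LS25}. Their theorem applies to individual forms. Its hypotheses include non-parallel weight, ordinarity at a split prime, and big image. For $g=3$, Liu \cite{Liu19} bounds central Selmer groups for elliptic curves over cubic fields. We know of no comparable result in parallel weight for $g\geq4$.

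The deep inputs to this paper are the potential automorphy theorem of Barnet-Lamb--Gee--Geraghty--Taylor \cite{BLGGT14} and the theorem of Thorne \cite{Tho22}, which extends work of Newton--Thorne \cite{NT23}. Tensor products in sufficiently spread out weights are already treated in \cite{BLGGT14}. The idea of bounding a Selmer group by placing it in the adjoint of an induced representation goes back to Mazur--Tilouine \cite{MT90}, who used it for anticyclotomic characters. Counting automorphic forms by Harris's theorem on Iwasawa modules follows Calegari--Emerton \cite{CE09}. Specialization of Selmer groups in families is a standard technique, for which we use \cite{Nek06}.

\section{Background on Asai representations}

In this section, we collect the standard facts on Galois representations, Selmer groups and Hecke algebras that we need.

\subsection{Notation.}
We fix an embedding $\overline\Q\subset\mathbb C$ and an isomorphism $\mathbb C\cong\Qpb$, and put $I=\Hom(F,\overline\Q)$. Let $E\subset\Qpb$ be a finite extension of $\Q_p$ containing $\widetilde F$, with ring of integers $\cO$. The cyclotomic character $\epsilon$ has Hodge--Tate weight $1$. The letter $\kappa$ denotes a continuous character $\Gamma\to\Qpb^\times$. Let $\Sigma$ be a finite set of places of $\Q$ containing $p$ and $\infty$, outside which $F$ is unramified and $U^{(p)}$ is hyperspecial, and write $G_\Sigma=G_{\Q,\Sigma}$.

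A \emph{weight} is a tuple $k=(k_\tau)_{\tau\in I}$ of positive even integers. A \emph{form of weight $k$} is a cuspidal automorphic representation of $G(\A)$ whose component at $\tau$ is the discrete series of weight $k_\tau$. It \emph{lies in} a tower if $\mu_n(\pi)\neq0$ for some $n$. Here $e_{\ord}$ is defined by the integrally normalized operator $\mathcal U_p$ of weight $k$, so that ``ordinary'' means nearly ordinary in Hida's sense. For $J\subseteq I$ we put
$$
w_J(k)=\frac12\Bigl(\sum_{\tau\in J}(k_\tau-1)-\sum_{\tau\notin J}(k_\tau-1)\Bigr).
$$
In parallel weight two, $w_J(k)=|J|-m$.

\subsection{Galois representations.}\label{galois}
A form $\pi$ of weight $k$ has an irreducible representation $\rho_\pi:G_F\to\GL_2(\Qpb)$ of determinant $\epsilon$, which belongs to a compatible system \cite{Car86,Tay89}. It is de Rham, with labelled Hodge--Tate weights $k_\tau/2$ and $1-k_\tau/2$ \cite{Ski09}. Its Weil--Deligne representations away from $p$ are pure of weight $-1$ \cite{Bla06}.

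Write $\Ind_F^\Q\rho_\pi=\bigoplus_{\tau\in I}W_\tau$, where $\gamma W_\tau=W_{\gamma\tau}$ for $\gamma\in G_\Q$. The \emph{Asai representation} is
$$
V_\pi=\Bigl(\bigotimes_{\tau\in I}W_\tau\Bigr)(-m).
$$
The determinant gives a $G_\Q$-equivariant family of alternating pairings $W_\tau\times W_\tau\to\Qpb(1)$, so $V_\pi$ is self-dual. It is pure of weight $0$, complex conjugation has trace $0$ on it, and its Hodge--Tate weights are the $w_J(k)$.

If $\pi$ is ordinary and $v\mid p$, then $\rho_\pi$ contains a unique $G_{F_v}$-stable line with Hodge--Tate weights $k_\tau/2$ \cite{Hid89b}. These lines induce lines $W_\tau^+\subset W_\tau$ which are permuted by $G_{\Q_p}$.

\begin{defin}\label{fil}
In the ordinary tower we put
$$
\sF_\pi=\sum_{|J|>m}\Bigl(\bigotimes_{\tau\in J}W_\tau^+\otimes\bigotimes_{\tau\notin J}W_\tau\Bigr)(-m)\subset V_\pi .
$$
This subspace is $G_{\Q_p}$-stable, and its Hodge--Tate weights are the $w_J(k)$ with $|J|>m$. In the full tower we put $\sF_\pi=0$. In both cases we write $Q_\pi=V_\pi/\sF_\pi$.
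\end{defin}

\subsection{Selmer groups.}
For a de Rham representation $W$ of $G_{\Q_p}$, let $h^+(W)$ be the number of its positive Hodge--Tate weights, counted with multiplicity.

\begin{lem}\label{local}
Let $W$ be a de Rham representation of $G_{\Q_p}$.

\noindent (a) If all Hodge--Tate weights of $W$ are $\leq0$ and $H^0(\Q_p,W)=0$, then $H^1_f(\Q_p,W)=0$.

\noindent (b) If all Hodge--Tate weights of $W$ are $\geq2$, then $H^1_f(\Q_p,W)=H^1(\Q_p,W)$.
\end{lem}

\begin{proof}
By \cite[Corollary 3.8.4]{BK90}, $\dim H^1_f(\Q_p,W)=h^+(W)+\dim H^0(\Q_p,W)$. This gives (a). In (b), neither $W$ nor $W^*(1)$ has the weight $0$, so $H^0(\Q_p,W)=H^2(\Q_p,W)=0$. Both spaces therefore have dimension $\dim W$.
\end{proof}

For a representation $W$ of $G_\Sigma$ which is de Rham at $p$, Poitou--Tate duality gives
\begin{equation}\label{euler}
h^1_f(W)-h^1_f(W^*(1))=h^0(W)-h^0(W^*(1))+h^+(W)-\dim W^{c=1};
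\end{equation}
see \cite[II.2.2]{FPR94}. Here $h^1_f$ and $h^0$ are the dimensions of $H^1_f(\Q,-)$ and $H^0(\Q,-)$, and $c$ is a complex conjugation.

\subsection{Hecke algebras.}
Let $\cG_n=1+p^n(\cO_F\otimes\Z_p)$ in the ordinary tower, and let $\cG_n=U_{n,p}$ in the full tower. In both cases $\cG=\cG_1$ is a uniform pro-$p$ group of dimension $d$, and $[\cG:\cG_n]=p^{d(n-1)}$.

Since $g$ is even, there is a totally definite quaternion algebra $D/F$ which is split at every finite place. We use the control theorem for $D^\times/F^\times$, because it needs no localization at a maximal ideal.

\begin{prop}\label{control}
For each tower there are a finite free $\cO[[\cG]]$-module $M$ and a commutative $\cO$-algebra $\T\subseteq\End_{\cO[[\cG]]}(M)$ with the following properties.

\noindent (a) The ring $\T$ is a finite product of complete Noetherian local rings with finite residue fields.

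\noindent (b) For each weight $k$ there is a non-zero finite-dimensional $E$-representation $\xi_k$ of $\cG$ such that $\Hom_{\cO[[\cG_n]]}(M,\xi_k)\otimes_E\Qpb$ is a direct sum of continuous characters of $\T$. Each form $\pi$ of weight $k$ in the tower contributes a character $x_\pi$ with multiplicity $\mu_n(\pi)$. The number of remaining summands is bounded independently of $n$.

\noindent (c) There is a continuous function $t:G_{F,\Sigma}\to\T$ with $x_\pi\circ t=\tr\rho_\pi$ for all $\pi$ in the tower.

\noindent (d) In the ordinary tower, $\T$ is a finite $\cO[[\cG]]$-algebra. For each $v\mid p$ there is a character $\chi_v:G_{F_v}\to\T^\times$ such that $G_{F_v}$ acts by $x_\pi\circ\chi_v$ on the line of Section \ref{galois}.
\end{prop}

\begin{proof}
For the ordinary tower this is Hida theory with trivial central character \cite{Hid89a,Hid89b}. The module $M$ is the inverse limit of the duals of the spaces of ordinary forms of level $U_n$ on $D^\times/F^\times$, and $\xi_k$ is a character. The algebra $\T$ is generated by the spherical operators, the diamond operators and the $\mathcal U_v$.

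For the full tower, let $X=D^\times\backslash G(\A_f)/U^{(p)}$ and let $M$ be the module of $\cO$-valued measures on $X$. By neatness $X$ is a finite union of free $\cG$-orbits, so $M$ is finite free. Let $\T$ be the closure of the algebra generated by the Hecke operators outside $\Sigma$, and let $\xi_k=\bigotimes_\tau(\Sym^{k_\tau-2}\otimes\det^{1-k_\tau/2})$. The space in (b) is then the space of automorphic forms of weight $k$ and level $U_n$ on $D^\times/F^\times$. So (b) is the Jacquet--Langlands correspondence. The remaining summands occur only in weight two, and come from characters of order at most two which are unramified outside $\Sigma$.

The ring $\T$ is the inverse limit of the weight two Hecke algebras of finite level. Hence it carries a pseudocharacter $t$ which sends Frobenius elements to Hecke operators, and (c) follows from the Chebotarev density theorem. As $\cG$ is pro-$p$, the ring $\T$ is semilocal. Each of its local factors is a quotient of a universal pseudodeformation ring, which is Noetherian by \cite{Che14}.
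\end{proof}

We identify a form $\pi$ with the point $\ker x_\pi$ of $\Spec\T$ when we speak of $\pi$ lying in a subset. For $h\in\T$ we write $h(\pi)=x_\pi(h)$.

\section{Construction of a density on the Hecke algebra}

In this section, we show that the forms of any fixed weight concentrate at finitely many points of $\Spec\T$, and that these points do not depend on the weight.

\begin{thm}[Harris]\label{harris}
If $N$ is a finitely generated $\cO[[\cG]]$-module, then its coinvariants satisfy
$$
\dim_E(N_{\cG_n}\otimes_\cO E)=\rank(N)\,[\cG:\cG_n]+O(p^{(d-1)n}).
$$
\end{thm}

\begin{proof}
See \cite[Theorem 1.10]{Har79} and \cite[Theorem 2.1]{BLLS14}.
\end{proof}

For a subset $C\subseteq\Spec\T$, let $\mu_n(C,k)$ be the sum of $\mu_n(\pi)$ over the forms $\pi\in C$ of weight $k$.

\begin{prop}\label{density}
There is a finite set $P\subseteq\Spec\T$ such that the following hold for every constructible subset $C\subseteq\Spec\T$ and every weight $k$.

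\noindent (a) If $C\cap P=\emptyset$, then $\mu_n(C,k)=O(p^{(d-1)n})$.

\noindent (b) If $C\cap P\neq\emptyset$, then $\mu_n(C,k)/p^{dn}$ has a positive limit. In particular, $C$ contains a form of weight $k$.
\end{prop}

\begin{proof}
Suppose first that $C$ is closed, defined by an ideal $\mathfrak a$. By Proposition \ref{control}(b), $\mu_n(C,k)$ differs by a bounded amount from the dimension of $\Hom_{\cO[[\cG_n]]}(M/\mathfrak aM,\xi_k)$. This space is dual to $N_{\cG_n}\otimes E$, where $N$ is the tensor product of $M/\mathfrak aM$ with a $\cG$-stable lattice in $\xi_k^*$.

Tensoring with this lattice is exact, and it takes a free module of rank one to a free module of rank $\dim\xi_k$. Applying it to a finite free resolution, we get $\rank N=\rank(M/\mathfrak aM)\dim\xi_k$. Theorem \ref{harris} now gives
\begin{equation}\label{asymp}
\mu_n(C,k)=r(C)\,\dim\xi_k\cdot p^{d(n-1)}+O(p^{(d-1)n}),
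\end{equation}
where $r(C)=\rank(M/\mathfrak aM)$ is an integer independent of $k$.

The indicator function of a constructible set is an integral combination of indicator functions of closed sets. Hence \eqref{asymp} holds for every constructible $C$, with an integer $r(C)$ independent of $k$. The formula shows that $r$ is non-negative and finitely additive.

If $M=0$ there is nothing to prove. Otherwise, partition $\Spec\T$ into as many constructible sets $C_i$ with $r(C_i)>0$ as possible; there are at most $\rank M$ of them. By maximality, every constructible $C\subseteq C_i$ has $r(C)=0$ or $r(C)=r(C_i)$. The sets of the second kind are non-empty and closed under finite intersection. Since the constructible topology is compact, they have a common point $\fp_i$. If $r(C)=0$, then $\fp_i\in C_i\smallsetminus C$. Thus $r(C)>0$ if and only if $\fp_i\in C$, and we may take $P=\{\fp_i\}$.
\end{proof}

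The group $G_{F,\Sigma}$ has finitely many quadratic characters $\eta$. For each of them, the elements $t(\gamma)$ with $\eta(\gamma)=-1$ cut out a closed subset of $\Spec\T$. Let $Z_{\mathrm{CM}}$ be the union of these subsets. A form lies in $Z_{\mathrm{CM}}$ if and only if it has CM. The next result is needed only to justify the words ``almost all''.

\begin{prop}\label{size}
Let $k$ be a weight. In the full tower, $\mu_n(\Spec\T\smallsetminus Z_{\mathrm{CM}},k)/p^{dn}$ has a positive limit. The same holds in the ordinary tower if it contains a non-CM form.
\end{prop}

\begin{proof}
In the full tower, a CM form of weight $k$ and level $U_n$ is induced from a Hecke character of one of finitely many fields. The character has one of finitely many infinity types, prescribed restriction to $\A_F^\times$, and conductor dividing a fixed multiple of $p^n$. There are $O(p^{gn})$ such characters. We also have $\mu_n(\pi)=O(p^{gn})$ uniformly in $\pi$, by \cite{Cas73}. So the CM forms contribute $O(p^{2gn})$, and the claim follows from \eqref{asymp} because $M\neq0$.

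In the ordinary tower, choose a minimal prime $\fp\notin Z_{\mathrm{CM}}$ of $\T$, with closure $Z$. The algebra $\T$ acts faithfully on the free module $M$, so $\fp$ lies over the zero ideal of $\cO[[\cG]]$ and $r(Z)>0$. The set $Z\cap Z_{\mathrm{CM}}$ has smaller dimension, so $r(Z\cap Z_{\mathrm{CM}})=0$.
\end{proof}

\section{Vanishing of Selmer groups in generic weights}

In this section, we prove that $H^1_f(\Q,V_\pi\otimes\psi)$ vanishes when the weight of $\pi$ is generic in the following sense.

\begin{defin}
A weight $k$ is \emph{generic} if $\sum_\tau c_\tau(k_\tau-1)\neq0$ for every non-zero $(c_\tau)\in\{-1,0,1\}^I$.
\end{defin}

\subsection{The results of Barnet-Lamb--Gee--Geraghty--Taylor and Thorne.}

\begin{thm}[Barnet-Lamb--Gee--Geraghty--Taylor]\label{blggt}
Let $L_0$ be a totally real field and let $L_1/L_0$ be a finite Galois extension. Consider a weakly compatible system of irreducible representations of $G_{L_0}$, with distinct Hodge--Tate weights at each embedding. Suppose that its members are symplectic with totally odd multipliers, or orthogonal with totally even multipliers, and that the multipliers are compatible. Then there is a finite totally real extension $L/L_0$, linearly disjoint from $L_1$, over which the system is attached to a regular algebraic cuspidal automorphic representation.
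\end{thm}

\begin{proof}
See \cite[Theorem 5.4.1]{BLGGT14}.
\end{proof}

\begin{thm}[Thorne]\label{thorne}
Let $K$ be an imaginary CM field with maximal totally real subfield $L$. Let $R$ be the $p$-adic representation attached to a regular algebraic, cuspidal, polarized automorphic representation of $\GL_N(\A_K)$. If $R$ is irreducible on $G_{K(\mu_{p^\infty})}$, then $H^1_f(L,\ad R)=0$.
\end{thm}

\begin{proof}
This is the main theorem of \cite{Tho22}.
\end{proof}

Here $\ad R$ is $\End(R)$, with the action of $G_K$ extended to $G_L$ by means of the polarization. A complex conjugation acts as minus the adjoint for the corresponding pairing. We will apply the theorem to two different polarizations of the same representation.

\subsection{An induced representation.}

\begin{lem}\label{image}
Let $\pi$ be a non-CM form of generic weight and let $L\supseteq\widetilde F$ be a number field. The Zariski closure of the image of $[G_L,G_L]$ in $\prod_\tau\GL(W_\tau)$ contains $\prod_\tau\SL(W_\tau)$. The same holds for every member of the compatible system of $\pi$.
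\end{lem}

\begin{proof}
The Zariski closure of the image of $G_L$ is reductive. Let $\mathfrak h$ be the derived algebra of its Lie algebra. The representation $\rho_\pi$ is irreducible, is not induced, and has distinct Hodge--Tate weights. It therefore remains irreducible on every open subgroup, and so $\mathfrak h$ surjects onto each $\mathfrak{sl}(W_\tau)$.

As $\mathfrak h$ is semisimple, it equals $\bigoplus_\tau\mathfrak{sl}(W_\tau)$ unless two of these surjections have the same kernel. In that case $\mathfrak{sl}(W_\tau)\cong\mathfrak{sl}(W_{\tau'})$ on an open subgroup of $G_L$, for some $\tau\neq\tau'$. Comparing Hodge--Tate weights, we find that two entries of $k$ are equal. This contradicts genericity.
\end{proof}

\begin{thm}\label{generic}
Assume \textup{(H)}, and let $\pi$ be a non-CM form of generic weight. Then we have $H^1_f(\Q,V_\pi\otimes\psi)=0$ for every $\psi$.
\end{thm}

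\begin{proof}
Let $\sigma$ be as in (H). Choosing every second element in each cycle of $\sigma$, we obtain a set $S\subset I$ with $\sigma S=I\smallsetminus S$. Let $F_0\subset F_1$ be the subfields of $\widetilde F$ fixed by $\sigma$ and $\sigma^2$. They are totally real, and $F_1/F_0$ is quadratic, with character $\delta$ say. Put
$$
A=\bigotimes_{\tau\in S}W_\tau,\qquad B=\bigotimes_{\tau\notin S}W_\tau,\qquad R=A\oplus B .
$$
The group $G_{F_1}$ preserves $A$ and $B$, and the other elements of $G_{F_0}$ exchange them. So $R$ is a representation of $G_{F_0}$. It belongs to a weakly compatible system, and the three properties below hold for every member of that system.

\emph{Regularity.} At a given embedding of $F_0$, the Hodge--Tate weights of $R$ are the numbers
$$
\frac m2+\frac12\sum_{\tau\in S'}\pm(k_\tau-1)\qquad\text{and}\qquad\frac m2+\frac12\sum_{\tau\notin S'}\pm(k_\tau-1),
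$$
for some Galois translate $S'$ of $S$. They are distinct because $k$ is generic.

\emph{Irreducibility.} As representations of $\prod_\tau\SL(W_\tau)$, the spaces $A$ and $B$ are irreducible and not isomorphic. By Lemma \ref{image}, $R$ is therefore irreducible on $G_{L'}$ whenever $L'\supseteq F_0$ is an abelian extension of a number field and $F_1\not\subseteq L'$.

\emph{Self-duality.} The pairings on the $W_\tau$ give $(-1)^m$-symmetric pairings $b_A$ on $A$ and $b_B$ on $B$. The two pairings $b_A\oplus b_B$ and $b_A\oplus(-b_B)$ on $R$ are preserved by $G_{F_0}$ up to the multipliers $\nu=\epsilon^m$ and $\nu=\epsilon^m\delta$ respectively. Both multipliers take the value $(-1)^m$ on every complex conjugation.

Choose $n\geq1$ such that $\psi$ has conductor dividing $p^n$. Let $L_0$ be the maximal totally real subfield of $F_0(\mu_{p^n})$ and let $L_1=F_1(\mu_{p^n})$. Since $p$ is unramified in $\widetilde F$, we have $[L_1:L_0]=4$. Theorem \ref{blggt} gives a totally real extension $L/L_0$, linearly disjoint from $L_1$, over which $R$ is automorphic.

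The field $K=L(\mu_{p^n})$ is a totally imaginary quadratic extension of $L$, with character $\eta$ say, and it does not contain $F_1$. The extension $K(\mu_{p^\infty})/K$ is pro-$p$ and $p$ is odd, so $K(\mu_{p^\infty})$ does not contain $F_1$ either. Hence $R$ is irreducible on $G_{K(\mu_{p^\infty})}$. In particular, the base change to $K$ of our automorphic representation is cuspidal.

Let $b$ be either of the two pairings, with multiplier $\nu$ and adjoint $X\mapsto X^*$, and let $c\in G_L$ be a complex conjugation. The pairing $(x,y)\mapsto b(x,cy)$ polarizes $R|_{G_K}$, and $c$ acts on $\ad R$ by $X\mapsto-cX^*c$. Writing $\End^\pm$ for the eigenspaces of $*$ on $\End(R)$, with their natural $G_L$-actions, we obtain
$$
\ad R=\End^-\oplus(\End^+\otimes\eta).
$$
The pairing $b$ identifies $\End(R)$ with $R\otimes R\otimes\nu^{-1}$, and identifies $*$ with $(-1)^m$ times the exchange of factors. So $\End^-$ and $\End^+$ are $\Sym^2R\otimes\nu^{-1}$ and $\bigwedge^2R\otimes\nu^{-1}$, in an order which depends only on $m$.

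The image of $A\otimes B$ is a direct summand of both $\Sym^2R$ and $\bigwedge^2R$. It is isomorphic to $V_\pi(m)$ in the first and to $V_\pi(m)\otimes\delta$ in the second. It follows that $V_\pi$ is a summand of $\End^-$ for one choice of $b$, and a summand of $\End^+$ for the other. Applying Theorem \ref{thorne} to both choices gives
$$
H^1_f(K,V_\pi)=H^1_f(L,V_\pi)\oplus H^1_f(L,V_\pi\otimes\eta)=0 .
$$
Finally, $\psi$ is trivial on $G_K$, so restriction embeds $H^1_f(\Q,V_\pi\otimes\psi)$ in $H^1_f(K,V_\pi)$.
\end{proof}

\begin{rem}\label{remH}
This is the only place where (H) is used. If $F/\Q$ is Galois, any involution satisfies (H). If the Galois group is $S_g$, a $g$-cycle does. If $g$ is a power of $2$, a Sylow $2$-subgroup acts transitively on $I$. It then contains an element without fixed points, and this element satisfies (H). The hypothesis fails for sextic fields with Galois group $A_4$.
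\end{rem}

\section{Proof of the main theorem}

In this section, we use Proposition \ref{density} to pass from generic weights to weight two.

\subsection{An open condition.}

\begin{defin}
Let $V$ be a $p$-adic representation of $G_\Sigma$ and let $Q$ be a quotient of $V|_{G_{\Q_p}}$. We call $(V,Q)$ \emph{good} if $H^0(\Q_p,Q)=0$ and the map $H^1(G_\Sigma,V)\to H^1(\Q_p,Q)$ is injective. We call $(\pi,\kappa)$ good if $(V_\pi\otimes\kappa,Q_\pi\otimes\kappa)$ is good.
\end{defin}

Number the embeddings of $F$ from $1$ to $g$, and let $k^*$ be the weight with $k^*_i=2^{g+2}+2^i$. If $c_i\in\{-1,0,1\}$, then $|\sum c_i2^i|<2^{g+1}$. So a relation $\sum c_i(k_i^*-1)=0$ forces $\sum c_i=0$ and $\sum c_i2^i=0$, and hence all $c_i=0$. Thus $k^*$ is generic. The same estimate gives $w_J(k^*)\geq2^{g+2}-1-2^g\geq2$ whenever $|J|>m$.

\begin{prop}\label{seed}
Assume \textup{(H)}, and let $\pi$ be a non-CM form of weight $k^*$ in the tower. Then $(\pi,\psi)$ is good for every $\psi$.
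\end{prop}

\begin{proof}
No $w_J(k^*)$ is zero, so $H^0(\Q_p,Q_\pi\otimes\psi)=0$. Let $z\in H^1(G_\Sigma,V_\pi\otimes\psi)$ have trivial image in $H^1(\Q_p,Q_\pi\otimes\psi)$. Its localization at $p$ comes from $H^1(\Q_p,\sF_\pi\otimes\psi)$. The weights of $\sF_\pi$ are at least $2$, so this localization lies in $H^1_f$ by Lemma \ref{local}(b).

For $\ell\neq p$, the codimension of $H^1_f(\Q_\ell,V_\pi\otimes\psi)$ in $H^1(\Q_\ell,V_\pi\otimes\psi)$ is the dimension of $H^0(\Q_\ell,V_\pi(1)\otimes\psi^{-1})$. This is zero by purity. So $z\in H^1_f(\Q,V_\pi\otimes\psi)$, and $z=0$ by Theorem \ref{generic}.
\end{proof}

\begin{prop}\label{target}
Let $\pi$ be a form of parallel weight two in the tower.

\noindent (a) Let $j\in\mathcal J$ with $j\leq0$. If $(\pi,\epsilon^j\psi)$ is good, then \eqref{BK} holds for $(j,\psi)$ and for $(1-j,\psi^{-1})$.

\noindent (b) If $(\pi,\kappa)$ is good for all but finitely many $\kappa$, then $V_\pi$ satisfies the weak Leopoldt conjecture.
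\end{prop}

\begin{proof}
(a) Put $W=V_\pi(j)\otimes\psi$. The weights of $Q_\pi$ are at most $0$ in the ordinary tower and at most $m$ in the full tower. In both cases the weights of $Q_\pi(j)\otimes\psi$ are at most $0$. By Lemma \ref{local}(a), $H^1_f(\Q,W)$ maps to zero in $H^1(\Q_p,Q_\pi(j)\otimes\psi)$. By injectivity, $H^1_f(\Q,W)=0$.

Purity shows that $W^*(1)$ has no $G_\Q$-invariants, and that $W$ has none if $j<0$. If $j=0$, then $W$ has no $G_{\Q_p}$-invariants, because $\sF_\pi$ has positive weights and $Q_\pi\otimes\psi$ has no invariants. Applying \eqref{euler} to $W^*(1)=V_\pi(1-j)\otimes\psi^{-1}$, we obtain
$$
\dim H^1_f(\Q,W^*(1))=\#\{J\subseteq I:|J|-m+1-j>0\}-2^{g-1}=s(1-j).
$$

(b) For each prime $\ell\in\Sigma$, the image of $G_{\Q_\ell}$ in $\Gamma$ is open. Hence, for all but finitely many $\kappa$, the pair $(\pi,\kappa)$ is good and all the groups $H^0(\Q_\ell,V_\pi\otimes\kappa)$ vanish. For such $\kappa$, the groups $H^2(\Q_\ell,V_\pi(1)\otimes\kappa^{-1})$ vanish by local duality. By Poitou--Tate duality, $H^2(G_\Sigma,V_\pi(1)\otimes\kappa^{-1})$ is then dual to the space of classes in $H^1(G_\Sigma,V_\pi\otimes\kappa)$ which are locally trivial on $\Sigma$. This space is zero.

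Since $G_\Sigma$ has $p$-cohomological dimension $2$, these global $H^2$ are the specializations of the Iwasawa module in the weak Leopoldt conjecture. That module is finitely generated, so it is torsion.
\end{proof}

\begin{lem}\label{open}
Let $\JJ$ be a complete Noetherian local ring with finite residue field of characteristic $p$. Let $\mathbf V$ be a finite $\JJ$-module with a continuous action of $G_\Sigma$, and let $\mathbf Q$ be a quotient of $\mathbf V|_{G_{\Q_p}}$. Suppose that $\mathbf V[1/h]$ and $\mathbf Q[1/h]$ are projective over $\JJ[1/h]$ for some $h\in\JJ$. Then there is an open set $\Omega\subseteq\Spec\JJ[1/h]$ with the following property. For every continuous $y:\JJ\to\Qpb$ with $y(h)\neq0$, the specialization $(\mathbf V_y,\mathbf Q_y)$ is good if and only if $\ker y\in\Omega$.
\end{lem}

\begin{proof}
Using continuous cochains, put
$$
C_1=C^\bullet(G_{\Q_p},\mathbf Q)[1/h],\qquad C_2=\operatorname{Cone}\bigl(C^\bullet(G_\Sigma,\mathbf V)[1/h]\to C_1\bigr)[-1].
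$$
These complexes have finitely generated cohomology \cite[\S4.2]{Nek06}. Taking continuous cochains is exact on finite $\JJ$-modules, so it commutes with tensoring by a finite $\JJ$-module $N$. The projectivity hypothesis therefore implies that the terms of $C_1$ and $C_2$ are flat over $\JJ[1/h]$. It also follows that $C_i\otimes_y\Qpb$ is the corresponding complex for $(\mathbf V_y,\mathbf Q_y)$.

Both Galois groups have $p$-cohomological dimension $2$, so $H^4(C_i\otimes N)=0$ for all $N$. Hence the cokernel of $C_i^4\to C_i^5$ is flat. Ending $C_i$ with this cokernel in degree $6$, we get a bounded complex of flat modules with finitely generated cohomology. The dimensions of the cohomology groups of its fibres are upper semicontinuous \cite[\S5]{Mum70}.

Let $\Omega$ be the open set on which the fibre of $C_1$ has no $H^0$ and the fibre of $C_2$ has no $H^1$. The long exact sequence of the cone shows that $\Omega$ has the required property.
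\end{proof}

\subsection{Families of Asai representations.}
Let $P'=P\smallsetminus Z_{\mathrm{CM}}$, with $P$ as in Proposition \ref{density}. Fix $\fp\in P'$ and put $\II=\T/\fp$. If $\Omega\subseteq\Spec\II$ is open and non-empty, then $\Omega\smallsetminus Z_{\mathrm{CM}}$ is constructible and contains $\fp$. So by Proposition \ref{density}(b), the non-CM forms of weight $k^*$ are Zariski dense in $\Spec\II$.

\begin{lem}\label{family}
There are $\II$-modules $\mathbf V$, $\mathbf Q$ and a non-zero $h\in\II$ as in Lemma \ref{open}, such that $(\mathbf V,\mathbf Q)$ specializes to $(V_\pi,Q_\pi)$ at every form $\pi\in\Spec\II[1/h]$.
\end{lem}

\begin{proof}
We use Wiles's construction \cite{Wil88}. Let $c\in G_F$ be a complex conjugation, and define elements of $\II$ by
$$
a^\pm(\gamma)=\tfrac12\bigl(t(\gamma)\pm t(c\gamma)\bigr),\qquad u(\gamma,\gamma')=a^+(\gamma\gamma')-a^+(\gamma)a^+(\gamma').
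$$
The $\rho_\pi$ are irreducible, so some $u_0=u(\gamma_0,\gamma_0')$ is non-zero. The function
$$
\rho(\gamma)=\begin{pmatrix}a^+(\gamma)&u(\gamma,\gamma_0')/u_0\\ u(\gamma_0,\gamma)&a^-(\gamma)\end{pmatrix}
$$
specializes to a conjugate of $\rho_\pi$ whenever $u_0(\pi)\neq0$. By density it is a representation. The translates of $\II^2$ span a finite module $\mathbf W\subseteq u_0^{-1}\II^2$ with a continuous action of $G_{F,\Sigma}$, and $\mathbf W[1/u_0]$ is free. Let $\mathbf V$ be the tensor induction of $\mathbf W$, twisted by $\epsilon^{-m}$. In the full tower we take $\mathbf Q=\mathbf V$ and $h=u_0$.

In the ordinary tower, let $\mathbf W_v^+\subseteq\mathbf W$ be the common kernel of the $\rho(\gamma)-\chi_v(\gamma)$ for $\gamma\in G_{F_v}$. This system of linear equations has rank one at a dense set of forms, so $\mathbf W_v^+$ has rank one. Choose a non-zero multiple $h$ of $u_0$ such that all $\mathbf W_v^+$ and $\mathbf W/\mathbf W_v^+$ become free over $\II[1/h]$. When $h(\pi)\neq0$, the module $\mathbf W_v^+$ specializes to the line of Section \ref{galois}. We define $\mathbf Q$ by the formula of Definition \ref{fil}.
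\end{proof}

\subsection{Proof of the main theorem.}

\begin{thm}\label{mainthm}
Assume \textup{(H)}. The following hold in each of the two towers.

\noindent (a) For almost all $\pi$, the weak Leopoldt conjecture holds for $V_\pi$.

\noindent (b) For almost all $\pi$, the equality \eqref{BK} holds for all but finitely many pairs $(j,\psi)$ with $j\in\mathcal J$.

\noindent (c) There is a finite set $\mathcal E$ of pairs $(j,\psi)$, none of which has $j\in\{0,1\}$, such that for each $(j,\psi)\notin\mathcal E$ with $j\in\mathcal J$, the equality \eqref{BK} holds for almost all $\pi$.
\end{thm}

\begin{proof}
Suppose that for each $\fp\in P'$ a property holds for the weight two forms in some non-empty open set $\Omega_\fp\subseteq\Spec\T/\fp$. The complement of $Z_{\mathrm{CM}}\cup\bigcup_\fp\Omega_\fp$ is constructible and does not meet $P$. By Proposition \ref{density}(a), the property holds for almost all $\pi$. It therefore suffices to find such open sets.

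Fix $\fp\in P'$, and let $\II,\mathbf V,\mathbf Q,h$ be as in Lemma \ref{family}. Choose a non-CM form $\pi_\fp\in\Spec\II[1/h]$ of weight $k^*$.

(a) and (b). The ring $\II[[\Gamma]]$ is a product of copies of $\II[[T]]$, indexed by the characters $\theta$ of $\Gamma$ of order dividing $p-1$. We normalize $T$ so that $T=0$ corresponds to $\theta$. Apply Lemma \ref{open} to each factor, and to the twist of $(\mathbf V,\mathbf Q)$ by the tautological character of $\Gamma$. By Proposition \ref{seed}, the resulting open set contains the point $(\pi_\fp,\theta)$.

Hence there is $f_\theta\in\II[[T]]$ whose constant term does not vanish at $\pi_\fp$, such that every point $(\pi,\kappa)$ of this factor with $hf_\theta\neq0$ is good. Let $\Omega_\fp$ be the locus where $h\prod_\theta f_\theta(0)$ does not vanish. It contains $\pi_\fp$. At any $\pi\in\Omega_\fp$, each $f_\theta$ specializes to a non-zero power series, which has finitely many zeros by Weierstrass preparation. So $(\pi,\kappa)$ is good for all but finitely many $\kappa$.

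The map $(j,\psi)\mapsto\epsilon^j\psi$ is injective, and $\mathcal J$ is stable under $j\mapsto1-j$. Parts (a) and (b) now follow from Proposition \ref{target}.

(c) Let $\mathcal E_0$ consist of all $\Gal(\Qpb/\Q_p)$-conjugates of the characters $\kappa$ for which some $(\pi_\fp,\kappa)$ is not good. This set is finite by the above. By Proposition \ref{seed}, it contains no character of finite order. Let $\mathcal E$ consist of the pairs $(j,\psi)$ and $(1-j,\psi^{-1})$ with $j\leq0$ and $\epsilon^j\psi\in\mathcal E_0$.

Let $\kappa=\epsilon^j\psi\notin\mathcal E_0$, and let $N_\kappa$ be the ring $\Z_p[\psi]$ with $\Gamma$ acting through $\kappa$. Apply Lemma \ref{open} over $\II$ to $(\mathbf V\otimes_{\Z_p}N_\kappa,\mathbf Q\otimes_{\Z_p}N_\kappa)$. The specialization at $\pi$ is the direct sum of the twists of $(V_\pi,Q_\pi)$ by the conjugates of $\kappa$. It is good at $\pi_\fp$. So $(\pi,\kappa)$ is good for all $\pi$ in a non-empty open subset of $\Spec\II$, and Proposition \ref{target}(a) completes the proof.
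\end{proof}

\begin{cor}\label{lastcor}
Assume \textup{(H)}, and let $H_n$ be as in the introduction. Then $\dim H^1_f(\Q,H_n(m))=O(p^{(g-1)n})$ and
$$
\dim H^1_f(\Q,H_n(m+1))=2^{-g-1}\binom gm\dim H_n+O(p^{(g-1)n}).
$$
\end{cor}

\begin{proof}
The hypothesis on $\mathfrak m$ implies that only non-CM cusp forms contribute to $H_n$. By \cite{BL84} and the semisimplicity theorem of \cite{Nek18},
$$
H_n(m)\otimes\Qpb\cong\bigoplus_\pi V_\pi^{\oplus\mu_n(\pi)},
$$
where $\pi$ runs over the weight two forms belonging to $\mathfrak m$. Let $j\in\{0,1\}$. The dimension of $H^1(G_\Sigma,V_\pi(j))$ is at most the sum of the dimensions of $H^1(G_\Sigma,-)$ over the Jordan--H\"older factors of the reduction of $V_\pi(j)$. It is therefore bounded independently of $\pi$. By Theorem \ref{mainthm}(c), the forms for which \eqref{BK} fails at $(j,1)$ contribute $O(p^{(g-1)n})$. Each of the other forms contributes $s(j)\mu_n(\pi)$ to the Selmer group and $2^g\mu_n(\pi)$ to $\dim H_n$.
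\end{proof}

\end{document}
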